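# Viscosity prevents blow-up in energy-supercritical defocusing wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove large-data global regularity for the viscous wave equation $u_{tt}-\Delta u+2\mu\sqrt{-\Delta}\,u_t+|u|^{p-1}u=0$ on $\mathbb R^d$ whenever $d-2-\frac4{p-1}<\mu(d-1)$. For every $\mu>0$ this range contains energy-supercritical powers. It contains all powers if $\mu\ge\frac{d-2}{d-1}$, in particular for the standard equation $\mu=\frac12$ on $\mathbb R^3$. The proof uses a new monotonicity formula with subcritical scaling. We deduce global well-posedness above the scaling regularity, and for random data of negative regularity. For damping of order greater than one, global regularity holds for all $d$, $p$ and $\mu$. For every order less than one, we construct blow-up from the inviscid profiles of Cadiot, Ionescu and Palasek.

## 1. Introduction

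Let $D=\sqrt{-\Delta}$, $f(u)=|u|^{p-1}u$ and $F(u)=|u|^{p+1}/(p+1)$. We study real solutions of

$$u_{tt}-\Delta u+2\mu D^\sigma u_t+f(u)=0,\qquad x\in\mathbb R^d, \tag{1}$$

where $d\ge3$, $p>1$, $\mu>0$ and $0\le\sigma\le2$. Write $\vec u=(u,u_t)$ and $\mathcal H^s=H^s\times H^{s-1}$. The energy $\int\frac12u_t^2+\frac12|\nabla u|^2+F(u)$ is nonincreasing, and $E$ denotes its initial value.

The main case is $\sigma=1$, the viscous nonlinear wave equation that Kuan and Čanić [KC] derived from fluid–structure interaction. It has the same scaling as the undamped equation. Put

$$s_c=\frac d2-\frac2{p-1},\qquad a_c=2(s_c-1)=d-2-\frac4{p-1}.$$

The equation is energy-supercritical when $a_c>0$, that is, when $p>\frac{d+2}{d-2}$.

### Previous results

*Order $\sigma=1$.* For $\mu=\frac12$ and odd $p$, the equation is ill-posed in $\mathcal H^s$ for $0<s<s_c$ [KC]. Kuan, Oh and Čanić [KOC] proved almost sure global well-posedness for $d=2$, $p=5$ and $s>-\frac15$. Liu [L] treated general powers on $\mathbb T^2$. In two dimensions every power is energy-subcritical.

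For $d\ge3$, the large-data theory known to me stops at $p=\frac{d+2}{d-2}$; see Carvalho–Cholewa [CC], Savostianov–Zelik [SZ] and Savostianov [Sa]. Working on bounded three-dimensional domains, Savostianov and Zelik record the expectation that $p=5$ is the critical growth. They also note that an unknown Lyapunov functional could remove this restriction, and that no blow-up example was known.

*Order $1<\sigma\le2$.* The known range is $p<(d+2\sigma)/(d-2\sigma)_+$. See Kalantarov–Zelik [KZ], Chen–Ding–Yang [CDY], and the work of Chueshov and of Yang–Ding–Li described in [CDY].

*No damping.* Smooth real solutions can blow up. Cadiot, Ionescu and Palasek [CIP] proved this for $(d,p)=(9,3),(7,5),(6,7)$ and in higher dimensions. Shao, Wei and Zhang [SWZ] proved it for $d\ge4$ and large odd $p$.

### New results

Let $Y=L^2\cap C_0(\mathbb R^d)$, with norm $\|\cdot\|_2+\|\cdot\|_\infty$. A solution is *regular* on an interval $I$ if $\vec u\in C(I;\mathcal H^2)$ and $u\in C(I;Y)$.

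**Theorem 1.** Let $\sigma=1$ and assume

$$d-2-\frac4{p-1}<\mu(d-1). \tag{2}$$

**(a)** All data in $\mathcal H^k$, with $k>d/2$ an integer, have a unique global regular solution. If $p$ is an odd integer, then $\vec u\in C([0,\infty);\mathcal H^k)$, so $C_c^\infty$ data give global smooth solutions.

**(b)** If $\max(a_c,0)<a<(d-1)\min(\mu,1)$, every regular solution on $[0,T]$ satisfies

$$\|u(t)\|_\infty\le C\Big(E^{1/2}t^{-\frac{d-2}2}+(Et^{-a})^{\frac2{(p-1)(a-a_c)}}\Big),\qquad C=C(d,p,\mu,a). \tag{3}$$

**(c)** All data in $(H^1\cap L^{p+1})\times L^2$ have a global weak solution satisfying (3). It is regular for $t>0$, and smooth there if $p$ is odd.

No smallness or symmetry is assumed. For example, smooth solutions of

$$u_{tt}-\Delta u+\sqrt{-\Delta}\,u_t+u^p=0\quad\text{on }\mathbb R^3$$

are global for every odd $p$.

**Corollary 2.** Let $\sigma=1$ and assume (2).

**(a)** If $p$ is odd, (1) is globally well-posed in $\mathcal H^s$ for every $s>s_c$.

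**(b)** If $s>-1/p$, the Wiener randomization of any pair in $\mathcal H^s$ almost surely has a unique global solution in $z+C([0,\infty);Y)$, where $z$ is its linear evolution.

For $\mu=\frac12$, part (a) is sharp up to the endpoint, by [KC]. Part (b) carries the theorem of [KOC] to energy-supercritical equations.

The next two results show that $\sigma=1$ is the dividing order.

**Theorem 3.** If $1<\sigma\le2$, the conclusion of Theorem 1(a) holds for all $d\ge3$, $p>1$ and $\mu>0$.

**Theorem 4.** Let $(d,p)\in\{(9,3),(7,5),(6,7)\}$. In each case below, (1) has a smooth solution on some interval $[0,T)$, with radial $C_c^\infty$ data, such that $\|u(t)\|_\infty\asymp(T-t)^{-2/(p-1)}$ as $t\uparrow T$.

**(a)** $0\le\sigma<1$ and $\mu>0$ is arbitrary.

**(b)** $\sigma=1$ and $\mu>0$ is small, provided the profile of [CIP] satisfies the nondegeneracy hypothesis (N) of Section 7.

Theorem 4 uses the computer-assisted existence theorem of the preprint [CIP], and part (b) is conditional on (N). The other results depend on neither. I do not claim uniqueness in Theorem 1(c), or that (2) is optimal.

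### The idea

When $\sigma=\mu=1$, the equation is $(\partial_t+D)^2u+f(u)=0$. By convexity, the modified energy density $e=\frac12(u_t+Du)^2+F(u)$ satisfies $\partial_te+De\le0$. It therefore obeys a maximum principle, although $u$ does not.

When $\mu<1$, a wave flux appears. We test against $|x-x_0|^{-a}$ and absorb the flux with sharp Hardy inequalities. The flux couples even functions only to odd ones, and the two Hardy constants have product $((d-1)^2-a^2)/4$. This gives monotonicity for $a<\mu(d-1)$, and the monotone quantity is subcritical when $a>a_c$.

The factorization and the unweighted multiplier $Du$ appear in [SZ].

## 2. Linear estimates and local theory

Let $S(t)$ be the linear solution operator. Let $z(t)$ and $W(t)g$ be the first components of $S(t)\vec u(0)$ and $S(t)(0,g)$. Solutions are defined by

$$\vec u(t)=S(t)\vec u(0)-\int_0^tS(t-t')\big(0,f(u(t'))\big)\,dt'. \tag{4}$$

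For each $\xi$, the quantity $|\xi|^2|\hat z|^2+|\hat z_t|^2$ is nonincreasing. Hence $S(t)$ is a contraction on every $\dot{\mathcal H}^m=\dot H^m\times\dot H^{m-1}$ and a strongly continuous semigroup on every $\mathcal H^m$. Also $|\widehat W(t,\xi)|\le t$. If $\sigma=1$, rescaling the damped oscillator gives

$$|\xi||\hat z(t)|+|\hat z_t(t)|\le Ce^{-c_0t|\xi|}\big(|\xi||\hat z(0)|+|\hat z_t(0)|\big). \tag{5}$$

Let $P_N,P_{\le N},P_{>N}$, for $N\in2^{\mathbb Z}$, be smooth Littlewood–Paley projections. Until Section 7 we assume $1\le\sigma\le2$.

**Lemma 5.** There is $N_*\ge0$, equal to $0$ if $\sigma=1$, such that for $N>N_*$,

$$\|P_NW(t)\|_{L^\infty\to L^\infty}\le CN^{-\sigma}e^{-c_0tN^{2-\sigma}},\qquad \int_0^\infty\|P_{>N}W(t)\|_{L^\infty\to L^\infty}\,dt\le CN^{-2}.$$

*Proof.* If $\sigma=1$, then $\widehat W=|\xi|^{-1}h(t|\xi|)$ with $h''+2\mu h'+h=0$, and all derivatives of $h$ decay exponentially. If $\sigma>1$ and $|\xi|$ is large, then

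$$\widehat W=\frac{e^{-tr_-}-e^{-tr_+}}{r_+-r_-},\qquad r_\pm=\mu|\xi|^\sigma\Big(1\pm\sqrt{1-\mu^{-2}|\xi|^{2-2\sigma}}\Big).$$

Here $r_-$, $r_+$ and $r_+-r_-$ are positive elliptic symbols of orders $2-\sigma$, $\sigma$ and $\sigma$.

In both cases $|\nabla_\xi^j\widehat W|\le C_jN^{-\sigma-j}e^{-c_0tN^{2-\sigma}}$ for $|\xi|\sim N$. This bounds the $L^1$ norm of the kernel and gives the first estimate. Integrating in $t$ and summing gives the second. ∎

Using Bernstein's inequality for low frequencies, we see that $W(t):L^2\cap L^\infty\to Y$ is bounded and norm-continuous in $t\ge0$. Three standard consequences follow.

**(L1) Existence and continuation.** Suppose that $z\in L^p([0,T];L^{2p}\cap C_0)$ for all $T$, and that $z\in C((0,\infty);Y)$. With $\|\cdot\|$ the norm of $L^{2p}\cap L^\infty$,

$$\|f(u)-f(v)\|_Y\le C(\|u\|+\|v\|)^{p-1}\|u-v\|.$$

Contraction gives a unique maximal solution with $u-z\in C([0,T^*);Y)$. If $T^*<\infty$, then $\|u\|_\infty$ is unbounded near $T^*$, since a bound on it controls $\|u\|_2$ by Gronwall's inequality.

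**(L2) Regularity.** If $u\in L^\infty_t(H^m\cap L^\infty)$, then $f(u)\in L^\infty_tH^m$. This holds for $m=0,1$, and for all integers $m\ge0$ if $p$ is odd. The integral in (4) then lies in $C_t\mathcal H^{m+1}$. By induction, data in $\mathcal H^k$, $k>d/2$, give a regular solution on $[0,T^*)$, which lies in $C_t\mathcal H^k$ if $p$ is odd.

**(L3) Smoothing.** Let $\sigma=1$. By (5), $S(t)$ maps every $\mathcal H^s$ into every $\mathcal H^m$ for $t>0$. Suppose a solution has data in some $\mathcal H^s$ and is locally bounded in $L^2\cap L^\infty$ for $t>0$. Restarting (4) at positive times in the induction of (L2) shows that it is regular for $t>0$, and smooth there if $p$ is odd.

## 3. Weighted inequalities

For $0<r<2$,

$$D^rv(x)=\gamma_r\,\mathrm{p.v.}\!\int\frac{v(x)-v(y)}{|x-y|^{d+r}}\,dy,\qquad\gamma_r>0.$$

Let $\varphi_0=1$ and $\varphi_1=x_j/|x|$. The Fourier transform formula for homogeneous functions [St, Ch. III, §3] gives, for $\ell=0,1$, $0\le r\le2$ and $0<b<d-r$,

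$$D^r(\varphi_\ell|x|^{-b})=\Lambda_\ell^r(b)\,\varphi_\ell|x|^{-b-r},\qquad \Lambda^r_\ell(b)=2^r\frac{\Gamma(\frac{\ell+b+r}2)\Gamma(\frac{d+\ell-b}2)}{\Gamma(\frac{\ell+b}2)\Gamma(\frac{d+\ell-b-r}2)}>0. \tag{6}$$

This holds in distributions, and pointwise for $x\ne0$. Directly from the formula,

$$\Lambda^1_\ell(d-1-b)=\Lambda^1_\ell(b),\qquad \Lambda_0^1(b)\Lambda_1^1(b)=b(d-1-b). \tag{7}$$

Convexity of $F$ gives the Córdoba–Córdoba inequality $f(v)D^rv\ge D^rF(v)$ [CoCo]. So for $v\in C_c^\infty$, $0\le r\le1$ and $0<a<d-r$,

$$\int|x|^{-a}f(v)D^rv\ge\Lambda^r_0(a)\int|x|^{-a-r}F(v). \tag{8}$$

Now fix $0<a<d-1$. Put $b=(d-1-a)/2$, $\lambda_\ell=\Lambda^1_\ell(b)$, and

$$B(v)=\int|x|^{-a}v\cdot Dv,\qquad\|v\|_*^2=\int|x|^{-a-1}|v|^2.$$

By (7), $4\lambda_0\lambda_1=(d-1)^2-a^2$. The next lemma uses the ground state method; compare [FS, DK].

**Lemma 6.** For $v\in C_c^\infty$ we have $B(v)\ge\lambda_0\|v\|_*^2$. If $v(-x)=-v(x)$, then $B(v)\ge\lambda_1\|v\|_*^2$.

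*Proof.* Split $v$ according to its parity in each coordinate. The pieces are orthogonal for both quadratic forms. If $v$ is odd, each nonzero piece is odd in some coordinate. For the second claim we may therefore assume that $v$ is odd in $x_j$.

We may also assume that $v$ vanishes near $0$. Indeed, let $\chi$ be a radial cutoff equal to $1$ near $0$, and put $v_\varepsilon=\chi(\cdot/\varepsilon)v$. Then $|Dv_\varepsilon|\le C\varepsilon^{-1}(1+|x|/\varepsilon)^{-d-1}$. Replacing $v$ by $v-v_\varepsilon$ changes both forms by $O(\varepsilon^{d-1-a})$.

Take $\ell=0$ for the first claim and $\ell=1$ for the second. Write $v=\psi g$, with $\psi=\varphi_\ell|x|^{-b}$ and $g\in C_c^\infty(\mathbb R^d\setminus\{0\})$. Expanding the integrands gives, for $x\neq0$,

$$2vDv-\psi D(\psi g^2)-\psi g^2D\psi=\gamma_1\int\frac{\psi(x)\psi(y)(g(x)-g(y))^2}{|x-y|^{d+1}}\,dy.$$

For $\ell=0$ the right side is nonnegative. For $\ell=1$, the function $g$ is even in $x_j$. Pair $y$ with its reflection $\bar y$ in the $j$th coordinate. The integral becomes

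$$\int_{x_jy_j>0}\psi(x)\psi(y)(g(x)-g(y))^2\big(|x-y|^{-d-1}-|x-\bar y|^{-d-1}\big)\,dy\ge0.$$

Multiply the resulting inequality by $|x|^{-a}$ and integrate. By (6),

$$2B(v)\ge\big(\Lambda^1_\ell(a+b)+\Lambda_\ell^1(b)\big)\|v\|_*^2.$$

Since $a+b=d-1-b$, both constants equal $\lambda_\ell$. ∎

**Lemma 7 (flux inequality).** For a scalar $q$ and a vector field $V$ in $C_c^\infty$,

$$\Big|\int q\,V\cdot\nabla|x|^{-a}\Big|\le\frac a{\sqrt{(d-1)^2-a^2}}\,\big(B(q)+B(V)\big).$$

*Proof.* Split $q$ and the components of $V$ into even and odd parts under $x\mapsto-x$. Since $\nabla|x|^{-a}$ is odd, the left side is at most

$$a\big(\|q_e\|_*\|V_o\|_*+\|q_o\|_*\|V_e\|_*\big)\le\frac a{2\sqrt{\lambda_0\lambda_1}}\big(B(q_e)+B(V_o)+B(q_o)+B(V_e)\big),$$

by Lemma 6. The last bracket equals $B(q)+B(V)$. ∎

**Smoothing the weights.** Let $0\le\eta\in C_c^\infty$ with $\int\eta=1$, and put $w_m=\eta*|x|^{-m}$ for $0<m<d$. These weights are smooth and bounded, with bounded derivatives.

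The inequalities above are linear in their weights. Translating and averaging against $\eta$ therefore gives the same inequalities with each $|x|^{-m}$ replaced by $w_m$. By density they then hold for functions in $H^1$, or in $H^1\cap L^\infty$ in the case of (8). The constants do not depend on $\eta$.

## 4. Proof of Theorem 1

### The monotonicity formula

If $\mu\le1$, set $\beta=\beta'=\mu$ and $c=\sqrt{1-\mu^2}$. If $\mu>1$, set $\beta=\mu-\sqrt{\mu^2-1}$, $\beta'=\mu+\sqrt{\mu^2-1}$ and $c=0$. In both cases $\beta+\beta'=2\mu$ and $\beta\beta'+c^2=1$. Define

$$q=u_t+\beta Du,\qquad V=c\nabla u,\qquad e=\tfrac12q^2+\tfrac12|V|^2+F(u).$$

Since $\beta^2+c^2\le1$, we have $\int e\le2E$.

**Proposition 8.** Let $\sigma=1$ and $0<a<(d-1)\min(\mu,1)$. There is $\kappa=\kappa(d,\mu,a)>0$ such that every regular solution on $[0,T]$ satisfies

$$\frac d{dt}\int w_ae+\kappa\int w_{a+1}e\le0, \tag{9}$$

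$$\sup_{x_0}\int\frac{e(t,x)}{|x-x_0|^a}\,dx\le2E\Big(\frac a{\kappa t}\Big)^a. \tag{10}$$

*Proof.* The equation gives

$$u_t+\beta Du=q,\qquad V_t+\beta DV=c\nabla q,\qquad q_t+\beta'Dq=c\operatorname{div}V-f(u).$$

We have $q,V\in C_tH^1\cap C^1_tL^2$, so $I=\int w_ae$ is differentiable. The two terms containing $qf(u)$ cancel, leaving

$$I'=-\beta'\!\int w_a\,qDq-\beta\!\int w_aV\cdot DV-c\!\int q\,V\cdot\nabla w_a-\beta\!\int w_af(u)Du.$$

If $\mu\ge1$, then $V=0$, and (9) follows from Lemma 6 and (8).

If $\mu<1$, the condition $a<\mu(d-1)$ is equivalent to

$$\frac{ca}{\sqrt{(d-1)^2-a^2}}<\mu.$$

By Lemma 7, the third term is absorbed by a fraction less than one of the first two. Lemma 6 and (8) again give (9).

Jensen's inequality gives $w_a\le w_{a+1}^{a/(a+1)}$. By Hölder's inequality,

$$I\le(2E)^{\frac1{a+1}}\Big(\int w_{a+1}e\Big)^{\frac a{a+1}}.$$

Thus $I'\le-\kappa(2E)^{-1/a}I^{1+1/a}$, which yields $I(t)\le2E(a/\kappa t)^a$. Let $\eta$ concentrate at $x_0$ and apply Fatou's lemma to obtain (10). ∎

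### The pointwise bound

Fix $a$ as in part (b). Such an $a$ exists by (2), since also $a_c<d-1$. Put

$$M(t)=\sup_{x_0}\int\frac{|u(t,x)|^{p+1}}{|x-x_0|^{a}}\,dx,\qquad \vartheta=\frac{(p-1)(d-a)}{2(p+1)}.$$

Then $(p+1)(1-\vartheta)=\frac{p-1}2(a-a_c)>0$, so $\vartheta<1$.

The kernel of $P_{\le N}$ is bounded in $L^1$, and is pointwise at most $CN^{d-a}|x|^{-a}$. Hölder's inequality gives

$$\|P_{\le N}u(t)\|_\infty\le C\big(N^{d-a}M(t)\big)^{\frac1{p+1}}. \tag{11}$$

For the high frequencies, start (4) at time $t/2$. By (5) and Cauchy–Schwarz, the Fourier transform of the linear term has $L^1$ norm at most $CE^{1/2}t^{-(d-2)/2}$. Let $m=\sup_{[t/2,t]}\|u\|_\infty$, which we may assume is positive. Lemma 5, (10) and (11) give, for every dyadic $N$,

$$\|u(t)\|_\infty\le CE^{1/2}t^{-\frac{d-2}2}+C\big(N^{d-a}Et^{-a}\big)^{\frac1{p+1}}+CN^{-2}m^p.$$

Given $\delta>0$, take the smallest dyadic $N$ for which the last term is at most $\delta m$. The middle term is then at most $C_\delta(Et^{-a})^{1/(p+1)}m^\vartheta$. Let $\Theta(t)$ be the bracket in (3). Young's inequality gives

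$$\|u(t)\|_\infty\le C_\delta\Theta(t)+2\delta\sup_{[t/2,t]}\|u\|_\infty.$$

The function $\Theta$ decreases, and $\Theta(t/2)\le K\Theta(t)$ with $K=K(d,p,a)$. The finite number $Q=\sup_{0<t\le T}\|u(t)\|_\infty/\Theta(t)$ therefore satisfies $Q\le C_\delta+2\delta KQ$. Taking $\delta=1/(4K)$ proves (b). Part (a) follows from (L1) and (L2).

For (c), approximate the data in $(H^1\cap L^{p+1})\times L^2$ by $C_c^\infty$ pairs. The resulting solutions $u_n$ have bounded energies, so a subsequence converges in $C_{\rm loc}L^2_{\rm loc}$ and almost everywhere to some $u$. The functions $f(u_n)$ are bounded in $L^\infty_tL^{(p+1)/p}$, and hence converge weak-$*$ to $f(u)$. So (4) passes to the limit in a Sobolev space of negative order, and (3) passes to the limit as well. Now apply (L3). ∎

## 5. Proof of Corollary 2

**(a)** Let $\delta=\max\{0,(p-1)(\frac d2-s)-1\}$. Since $s>s_c$, we have $\delta<1$. For all $s'\ge s$,

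$$\|v_1\cdots v_p\|_{H^{s'-1-\delta}}\le C\prod_j\|v_j\|_{H^{s'}}.$$

For $s'<d/2$, this follows by iterating the product law $H^{s_1}\cdot H^{s_2}\subset H^{s_1+s_2-d/2}$, valid for $s_i<d/2$ and $s_1+s_2>0$. The last condition holds because $p(\frac d2-s')<\frac{2p}{p-1}\le d$. For $s'=d/2$, first lower $s'$ slightly. For $s'>d/2$, use the algebra property.

By (5), $\|S(t)\|_{\mathcal H^{m-r}\to\mathcal H^m}\le Ct^{-r}$ for $r\ge0$ and $t\le1$. Contraction in $C_t\mathcal H^s$ gives local existence, uniqueness and Lipschitz dependence. Each restart of (4) at a positive time gains $(1-\delta)/2$ derivatives. The solution thus lies in every $\mathcal H^k$ for $t>0$, and Theorem 1 continues it globally.

**(b)** As in [KOC], the randomization is $u_j^\omega=\sum_{n\in\mathbb Z^d}g_{n,j}\,\psi(-i\nabla-n)u_j$. The translates of $\psi\in C_c^\infty$ form a partition of unity. The $g_{n,j}$ are centered, uniformly subgaussian, and independent apart from the reality condition $g_{-n,j}=\overline{g_{n,j}}$.

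For a Fourier multiplier $\mathfrak m$ and $2\le r<\infty$, the Khintchine, Minkowski and unit-scale Bernstein inequalities give

$$\|\mathfrak m u_j^\omega\|_{L^r(\Omega\times\mathbb R^d)}\le C_r\|\mathfrak m u_j\|_2.$$

We may assume $s<0$. Choose $\varepsilon>0$ with $p(\varepsilon-s)<1$. By (5),

$$\|\langle\nabla\rangle^\varepsilon z(t)\|_{L^r(\Omega\times\mathbb R^d)}\le C_{r,T}\,t^{s-\varepsilon}\|(u_0,u_1)\|_{\mathcal H^s},\qquad 0<t\le T.$$

Use this with $r=2p$ and with some $r>\max(2p,d/\varepsilon)$. Sobolev embedding gives $\mathbb E\int_0^T\|z\|^p_{L^{2p}\cap C_0}\,dt<\infty$.

So (L1) applies almost surely. By (L3) the solution is regular for $t>0$. Estimate (3), started at a positive time, excludes $T^*<\infty$. ∎

## 6. Proof of Theorem 3

Fix $\max(a_c,0)<a<d-2$. Put $\nu=2-\sigma\in[0,1)$ and

$$A=(2\mu)^{-1}D^\nu,\qquad\zeta=Au,\qquad q=u_t+\zeta,\qquad e=\tfrac12q^2+\tfrac12\zeta^2+F(u).$$

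The equation becomes $u_{tt}=-2\mu D^\sigma q-f(u)$, and $\zeta_t=A(q-\zeta)$. For a regular solution, $q,\zeta\in C_tH^1\cap C^1_tH^{-1}$. Reading integrals as dual pairings where needed, we get

$$\frac d{dt}\int w_ae=\int w_a\big[-2\mu\,qD^\sigma q+(q+\zeta)A(q-\zeta)\big]-\int w_af(u)Au. \tag{12}$$

The last integral is nonnegative by (8). With $w=|x|^{-a}$, we claim that for all $q,\zeta\in C_c^\infty$,

$$\int w\big[-2\mu\,qD^\sigma q+(q+\zeta)A(q-\zeta)\big]\le C\int wq^2. \tag{13}$$

If $\sigma=2$, then $A$ is a constant and $-\Delta w\ge0$, so (13) is immediate.

Let $1<\sigma<2$. For $r\in\{\nu,\sigma\}$, formula (6) gives

$$B_r(v):=\int wvD^rv=\frac{\Lambda_0^r(a)}2\int\frac{v^2}{|x|^{a+r}}+\frac{\gamma_r}2\iint w(x)\frac{(v(x)-v(y))^2}{|x-y|^{d+r}}.$$

Split these integrals at $|x|=\delta$ and $|x-y|=\delta$ respectively. The maximal function of $w$ is at most $Cw$, so $\int_{|x-y|>\delta}w(x)|x-y|^{-d-\nu}dx\le C_\delta w(y)$. Therefore

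$$B_\nu(q)\le C\delta^{\sigma-\nu}B_\sigma(q)+C_\delta\int wq^2. \tag{14}$$

Since $0<\nu<1$, the integral $\int|w(x)-w(y)||x-y|^{-d-\nu}dy$ converges, and by scaling it equals $C|x|^{-a-\nu}$. Cauchy–Schwarz gives

$$\Big|\int w(\zeta D^\nu q-qD^\nu\zeta)\Big|=\gamma_\nu\Big|\iint\frac{(w(x)-w(y))\,q(x)\zeta(y)}{|x-y|^{d+\nu}}\Big|\le CB_\nu(q)^{1/2}B_\nu(\zeta)^{1/2}.$$

Absorbing with the term $-B_\nu(\zeta)$, we find $\int w(q+\zeta)A(q-\zeta)\le CB_\nu(q)$. Together with (14) for small $\delta$, this proves (13).

Smooth the weight as in Section 3, and apply Gronwall's inequality to (12). With $M$ as in Section 4,

$$M(t)\le Ce^{Ct}\sup_{x_0}\int|x-x_0|^{-a}e(0,x)\,dx.$$

The supremum is finite. Indeed, $e(0)\in L^1\cap L^{d/2}$ for data in $\mathcal H^k$, and $|x|^{-a}\in L^\infty+L^{d/(d-2)}$.

Suppose $T^*<\infty$. For $T<T^*$, let $m=\sup_{[0,T]}\|u\|_\infty$. By (4), (11) and Lemma 5,

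$$m\le C+CN^{\frac{d-a}{p+1}}+CN^{-2}m^p\qquad(N>N_*),$$

with $C$ independent of $T$. Take $N^2$ comparable to a large multiple of $(1+m)^{p-1}$. Then $m\le C(1+m)^\vartheta+m/2$ with $\vartheta<1$. So $m$ is bounded independently of $T$, contradicting (L1). ∎

## 7. Proof of Theorem 4

Let $(d,p)$ be one of the three pairs, and put $\alpha=2/(p-1)$. We place the blow-up time at $0$. For $t<0$, write $\tau=\log(1/|t|)$ and $\rho=|x|/|t|$.

**Theorem** ([CIP, Theorem 1.1 and §2.2]). There are $\omega_*>0$, $\rho_*>1$ and a real-analytic function $U$ on $\mathbb R\times(-\rho_*,\rho_*)$ such that:

- $U$ is even in $\rho$, and $U(\theta+\pi,\rho)=-U(\theta,\rho)$;
- $\max_{0\le\rho\le1}|U(\theta,\rho)|\ge1$ for every $\theta$;
- $u_*=|t|^{-\alpha}U(\omega_*\tau,\rho)$ solves $u_{tt}-\Delta u+u^p=0$ for $\rho<\rho_*$.

Define $\mathcal P_\omega$ by $(\partial_t^2-\Delta)[|t|^{-\alpha}H(\omega\tau,\rho)]=|t|^{-\alpha-2}(\mathcal P_\omega H)(\omega\tau,\rho)$. Part (b) assumes the following.

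**(N)** For every real-valued finite linear combination $G$ of the functions $\rho^{2j}e^{in\theta}$, with $j\ge0$ and $n$ odd, the equation

$$(\mathcal P_{\omega_*}+pU^{p-1})H+\omega'\,\partial_\omega\mathcal P_\omega U\big|_{\omega=\omega_*}=G$$

has a solution $(H,\omega')$, where $\omega'\in\mathbb R$ and $H$ has the symmetries of $U$ and is smooth for $|\rho|<\rho_1$, for some $\rho_1>1$.

This is surjectivity of the linearization, which a Newton–Kantorovich proof such as that of [CIP] normally certifies. It is not part of their stated theorem, so I keep it as a hypothesis.

### 7.1 Extending the profile

Put $\lambda_*=e^{\pi/\omega_*}$. Then

$$u_*(t,x)=-\lambda_*^{-\alpha}u_*(t/\lambda_*,x/\lambda_*). \tag{15}$$

Fix $\delta>0$ with $1+\delta<\rho_*$. Cut off $\vec u_*(-1)$ radially outside $|x|\le1+\delta$, and let $\tilde u$ be the undamped solution with these data. By finite propagation speed, $\tilde u=u_*$ for $\rho\le1+\delta$. Energy conservation and radial symmetry give $|\tilde u|\le C|x|^{-(d-2)/2}$. Bounded solutions stay smooth, so, as in [CIP, §2.2], $\tilde u$ is smooth on $([-1,0]\times\mathbb R^d)\setminus\{(0,0)\}$.

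By uniqueness, $\tilde u$ satisfies (15) for $|x|<|t|+\delta$. Use (15) to extend it from this region to all of $\{t\le0\}\setminus\{(0,0)\}$, and call the extension $u_*$. It is a smooth solution. Scaling and compactness give

$$|\nabla_{t,x}^ju_*|\le C_j(|t|+|x|)^{-\alpha-j}. \tag{16}$$

The part of $\vec u_*(t)$ on $|x|\sim2^j$ has $\dot{\mathcal H}^m$ norm $O(2^{j(s_c-m)})$. Hence $\vec u_*\in C((-\infty,0);\dot{\mathcal H}^m)$ for all $m>s_c$.

### 7.2 The return map

Fix $s=\frac d2-\frac1{p-1}\in(s_c,\frac d2)$ and an integer $k>\frac d2+2$. Let $X$ be the Hilbert space of radial pairs in $\dot{\mathcal H}^s\cap\dot{\mathcal H}^k$. Spaces of this kind were used by Glogić to study self-similar blow-up. The radial $C_c^\infty$ pairs form a dense subspace $\mathcal D$, and the norm of $X$ controls the supremum of the first component.

The fractional Leibniz rule and the embeddings $\dot H^s\subset L^{d(p-1)}$ and $\dot H^1\subset L^{2d/(d-2)}$ give

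$$\|v_1\cdots v_p\|_{\dot H^{m-1}}\le C\sum_j\|v_j\|_{\dot H^m}\prod_{i\ne j}\|v_i\|_{\dot H^s},\qquad m\ge1. \tag{17}$$

So $\mathcal N(v,v')=(0,-v^p)$ is a bounded polynomial map on $X$. By (17) and Gronwall's inequality, a solution in $C_tX$ with data in $\mathcal D$ is smooth. Each derivative $\mathcal N'(g)$ is compact: for $g\in\mathcal D$ this is Rellich's theorem, and the general case follows by density.

For $\lambda>1$, define

$$R_\lambda(v,v')=-\big(\lambda^{-\alpha}v(\cdot/\lambda),\ \lambda^{-\alpha-1}v'(\cdot/\lambda)\big),\qquad\Phi_{\varepsilon,\lambda}(g)=R_\lambda\vec u(-1/\lambda).$$

Here $u$ solves (1) with viscosity $\varepsilon\ge0$ in place of $\mu$, and $\vec u(-1)=g$. By (15), $g_*=\vec u_*(-1)$ is a fixed point of $\Phi_{0,\lambda_*}$.

The linear flows $S_\varepsilon(t)$ are contractions on $X$. They, the operators $R_\lambda$, and their adjoints are strongly continuous in all parameters. Moreover, $u_*$ solves the damped equation up to an error that is $O(\varepsilon)$ in $C_tX$.

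Gronwall's inequality now shows that, for $(\varepsilon,\lambda,g)$ near $(0,\lambda_*,g_*)$, the map $\Phi$ is well defined and jointly continuous, and is $C^2$ in $g$ with uniform bounds. It also gives

$$\|\Phi_{\varepsilon,\lambda_*}(g_*)-g_*\|\le C\varepsilon. \tag{18}$$

By Duhamel's formula, the derivative in $g$ splits as

$$\Phi_{\varepsilon,\lambda}'(g)=T_{\varepsilon,\lambda}+K_{\varepsilon,\lambda}(g),\qquad T_{\varepsilon,\lambda}=R_\lambda S_\varepsilon(1-1/\lambda),\qquad\|T_{\varepsilon,\lambda}\|\le\lambda^{s_c-s}<1. \tag{19}$$

The operator $K_{\varepsilon,\lambda}(g)$ is compact and norm-continuous in $(\varepsilon,\lambda,g)$. To see this, expand it in the uniformly convergent iterated Duhamel series. Every term contains a compact, norm-continuous factor $\mathcal N'(\vec u(t))$. Composing such a factor with operators that are strongly continuous together with their adjoints preserves both properties.

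If $u$ solves (1), then $(-1)^n\lambda^{-n\alpha}u(\lambda^{-n}t,\lambda^{-n}x)$ solves it with viscosity

$$\varepsilon_n=\mu\lambda^{-n(1-\sigma)}.$$

An orbit $g_{n+1}=\Phi_{\varepsilon_n,\lambda}(g_n)$, $n\ge n_0$, therefore defines a solution of (1) on $[-\lambda^{-n_0},0)$. If $(\varepsilon_n,\lambda,g_n)$ stays close to $(0,\lambda_*,g_*)$, the rescaled solutions are uniformly close to $u_*$, and $\|u(t)\|_\infty\asymp|t|^{-\alpha}$. It remains to find such an orbit with $g_{n_0}\in\mathcal D$.

### 7.3 Constructing an orbit

The following is a version of the Lyapunov–Perron argument.

**Lemma 9.** Let $\Phi_n$ be maps into $X$, uniformly $C^2$ on a ball about $\bar g\in X$. Suppose that, for some $0<\kappa_0<1$,

$$\|\Phi_n(\bar g)-\bar g\|\le C\kappa_0^n,\qquad\Phi_n'(\bar g)=T_n+K_n,\qquad\|T_n\|\le\kappa_0.$$

Suppose also that $T_n^*\to T^*$ strongly and $K_n\to K$ in norm, with $K$ compact. Then for some $n_0$ there is an orbit $g_{n+1}=\Phi_n(g_n)$, $n\ge n_0$, with $g_{n_0}\in\mathcal D$ and $g_n\to\bar g$.

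*Proof.* The operator $L=T+K$ has essential spectral radius at most $\kappa_0$. Choose $\kappa_1\in(\kappa_0,1)$ so that the circle of radius $\kappa_1$ misses its spectrum. This circle gives a spectral splitting $X=X_-\oplus X_+$, where the outer part $X_+$ is finite-dimensional. By density, $X_-$ has a complement $X_0\subset\mathcal D$. Let $\Pi$ be the projection onto $X_-$ along $X_0$.

Let $\mathcal S$ be the space of sequences $(h_j)_{j\ge0}$ in $X$ with norm $\sup_j\kappa_1^{-j}\|h_j\|$. The map

$$\mathcal Ah=\big(\Pi h_0,\ (h_{j+1}-Lh_j)_j\big)$$

is an isomorphism from $\mathcal S$ to $X_-\times\mathcal S$. Indeed, the $X_+$ components are determined by summing backward from infinity. Together with $\Pi h_0$, they determine $h_0$. The $X_-$ components then follow by forward iteration.

Define $\mathcal A_n$ by replacing $L$ with $T_{n+j}+K$. Let $J_n(h_0,y)$ be the sequence starting at $h_0$ with $h_{j+1}=T_{n+j}h_j+y_j$, and define $J$ in the same way from $T$. These are uniformly bounded isomorphisms $X\times\mathcal S\to\mathcal S$, and

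$$\mathcal A_nJ_n(h_0,y)=\big(\Pi h_0,\ y-KJ_n(h_0,y)\big).$$

For fixed $i$, compactness of $K$ gives $\|K(T_{n+i}\cdots T_n-T^{i+1})\|\to0$. Longer products contribute a geometric tail with ratio $\kappa_0/\kappa_1$. Hence $\mathcal A_nJ_n\to\mathcal AJ$ in norm, and the inverses $\mathcal A_n^{-1}$ exist and are uniformly bounded for large $n$.

Put $Q_n(h)=\Phi_n(\bar g+h)-\bar g-(T_n+K)h$. On the ball of radius $r$, its Lipschitz constant is at most $Cr+\|K_n-K\|$. Also $\|Q_n(0)\|\le C\kappa_0^n$. Choose $r$ small, then $n_0$ large, then $\phi\in\mathcal D$ close to $\bar g$. Contraction in the ball of radius $r$ of $\mathcal S$ solves

$$\mathcal A_{n_0}h=\big(\Pi(\phi-\bar g),\ (Q_{n_0+j}(h_j))_j\big).$$

Then $g_{n_0+j}=\bar g+h_j$ is the required orbit, since $g_{n_0}\in\phi+X_0\subset\mathcal D$. ∎

**Proof of Theorem 4(a).** If $\sigma<1$, then $\varepsilon_n\to0$ geometrically. By (18) and (19), Lemma 9 applies to $\Phi_n=\Phi_{\varepsilon_n,\lambda_*}$ and $\bar g=g_*$. ∎

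### 7.4 Proof of Theorem 4(b)

Now $\varepsilon_n=\mu$ for all $n$. By Lemma 9 for a constant sequence of maps, it suffices to find a fixed point $g$ of $\Phi_{\mu,\lambda}$ with $(\lambda,g)$ near $(\lambda_*,g_*)$.

Let $L=\Phi'_{0,\lambda_*}(g_*)=T+K$ as in (19). Let $Z=\partial_\lambda\Phi_{0,\lambda}(g_*)|_{\lambda=\lambda_*}$, which exists in $X$ by (16). Rescalings of $u_*$ also satisfy (15), so $LZ=Z$. Near the unit ball, $Z$ is a nonzero multiple of the Cauchy data at $t=-1$ of $|t|^{-\alpha}U_\theta(\omega_*\tau,\rho)$. This function solves the linearized equation and does not vanish identically in the cone, so $Z\ne0$.

*Step 1: $\operatorname{Ran}(I-L)+\mathbb RZ=X$.* The operator $I-L$ is Fredholm of index zero, so this sum is closed. Let $\ell\in X^*$ annihilate it. We show that $\ell=0$.

Suppose $g$ vanishes on $|x|<1+\delta'$, with $\delta'>0$. By finite propagation speed, $L^ng$ vanishes on $|x|<1+\delta'\lambda_*^n$. Since $K$ is compact, its norm on these subspaces tends to zero. As $\|T\|<1$, we get $L^ng\to0$, and so $\ell(g)=\ell(L^ng)=0$. Thus $\ell(g)$ depends only on $g$ near the closed unit ball.

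For a smooth, radial, compactly supported forcing $\phi$, solve

$$v_{tt}-\Delta v+pu_*^{p-1}v=\phi$$

with zero data at $t=-1$, and put $\Psi(\phi)=R_{\lambda_*}\vec v(-1/\lambda_*)$.

Take $G,H,\omega'$ as in (N). Near the cone, the function

$$v=|t|^{-\alpha}(H+\omega'\tau U_\theta)(\omega_*\tau,\rho)$$

solves this equation with forcing $\tilde G=|t|^{-\alpha-2}G(\omega_*\tau,\rho)$. Near the closed unit ball, $R_{\lambda_*}\vec v(-1/\lambda_*)-\vec v(-1)$ is a multiple $c'Z$ of $Z$.

Choose $g\in\mathcal D$ equal to $\vec v(-1)$ near that ball, and fix a radial cutoff $\chi$ equal to $1$ on $|x|\le2$. Finite propagation speed gives $Lg+\Psi(\chi\tilde G)=g+c'Z$ near the closed unit ball. Hence $\ell(\Psi(\chi\tilde G))=0$.

By Fourier and polynomial approximation, the functions $\tilde G$ approximate any radial $\phi\in C_c^\infty((-1,-1/\lambda_*)\times\mathbb R^d)$ locally in $C^k$. Also, $\Psi((1-\chi)\phi)$ vanishes near the closed unit ball. So $\ell(\Psi(\phi))=0$ for all such $\phi$.

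Every $g\in\mathcal D$ has the form $\Psi(\phi)$. To see this, solve the homogeneous linearized equation backward from $R_{\lambda_*}^{-1}g$, and multiply by a time cutoff equal to $0$ near $-1$ and to $1$ near $-1/\lambda_*$. Therefore $\ell=0$.

*Step 2: the fixed point.* For $(g,b)\in X\times\mathbb R$, consider the system

$$(I-T_{\varepsilon,\lambda})^{-1}\big(g-\Phi_{\varepsilon,\lambda}(g)+bZ\big)=0,\qquad\langle g-g_*,Z\rangle=0.$$

The left sides are jointly continuous. By (19) and compactness of $K$, their derivative in $(g,b)$ is norm-continuous in all variables. At $(g,b,\varepsilon,\lambda)=(g_*,0,0,\lambda_*)$ this derivative has index zero. It is onto by Step 1 and $LZ=Z\neq0$, so it is invertible.

The implicit function theorem with continuous parameters gives a continuous solution $(g,b)(\varepsilon,\lambda)$. When $\varepsilon=0$, the pair $(g_*,\lambda-\lambda_*)$ solves the system up to $o(|\lambda-\lambda_*|)$. Hence $b(0,\lambda)=(\lambda-\lambda_*)(1+o(1))$, which changes sign at $\lambda_*$.

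For small $\mu>0$, the intermediate value theorem gives $\lambda$ near $\lambda_*$ with $b(\mu,\lambda)=0$. Then $g(\mu,\lambda)$ is the required fixed point. ∎

For each of these three pairs, (2) holds when $\mu>2/3$. Under (N), the same viscous equation therefore has blow-up for small viscosity and is globally regular for $\mu>2/3$.
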